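\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\sss}{\par\vspace{5pt}\noindent\refstepcounter{equation}{\bfseries(\theequation)}\ }

\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
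\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Poles of high order for Calabi-Yau varieties]{Poles of high order of motivic zeta functions of Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the motivic zeta function of an arbitrary projective Calabi-Yau variety of dimension $n$ over $\C(\!(t)\!)$. We show that only its largest pole can have order $n$ or more, and that every pole of order at least $n-1$ gives rise to a monodromy eigenvalue. More precisely, distinct poles of this kind account for distinct Jordan blocks of size at least $n-1$. This proves the Monodromy Property of Halle and Nicaise for all surfaces, and for all multiple poles in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective and geometrically connected variety of dimension $n\geq 2$ over $K=\C(\!(t)\!)$, and suppose that $X$ carries a volume form $\omega$. The motivic integrals of $\omega$ over the finite extensions of $K$ are the coefficients of a rational power series $Z_{X,\omega}(T)$, the motivic zeta function. Its poles are rational numbers, of order at most $n+1$. Halle and Nicaise \cite{HN18} asked whether $X$ always has the \emph{Monodromy Property}: for every pole $q$, the number $\exp(2\pi i q)$ should be a monodromy eigenvalue on the cohomology of $X$. This is a global form of the monodromy conjecture of Igusa, Denef and Loeser.

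The property is known for abelian varieties \cite{HN11}, for varieties with an equivariant Kulikov model \cite{HN18}, and for Kummer surfaces \cite{Ov}. There are further results on triple-point free degenerations of K3 surfaces \cite{Ja}, Hilbert schemes of points \cite{Pa} and birational invariance \cite{LN}. For an arbitrary $X$, as far as we know, only the largest pole has been understood. It gives an eigenvalue, and it is the only pole that can have order $n+1$ \cite[\S3]{HN18}. The other poles are harder to control, because a model of $X$ produces many candidates and most of them cancel.

In this article we treat all poles of order $n$ and $n-1$, without any assumption on the degeneration. Our main result, Theorem \ref{thm:main}, has two parts. First, \emph{every pole other than the largest has order at most $n-1$}. Second, for every root of unity $\lambda$, \emph{the number of poles $q$ of order at least $n-1$ with $\exp(2\pi iq)=\lambda$ is at most the number of Jordan blocks of monodromy on $H^n$ with eigenvalue $\lambda$ and size at least $n-1$}. Both bounds are attained in every dimension. For $n=2$ this gives the full Monodromy Property. For $n\geq 3$ we fall short of it, since poles of order at most $n-2$ are not covered. For threefolds, what remains are the simple poles.

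Let us describe the method. A pole of order $n-1$ comes from strata of dimension at most two in the special fiber of a normal crossings model. We follow these strata through a Minimal Model Program (MMP). Points turn out not to occur, and the contribution of each curve can be distributed over the surfaces that contain it. Each surface then contributes a regularized principal value integral of a two-form on a cyclic cover. If this form has a non-zero period at some stage of the MMP, we obtain a Jordan block. If it has none, we show that the integral is unchanged by every step of the MMP, and that it vanishes on the last model where the surface appears. Such integrals are not birational invariants, and the central point is that a negative contraction can only change the integral by exhibiting a non-zero period (Proposition \ref{prop:key}).

Several ingredients come from the local theory of hypersurface singularities. Nicaise and Xu \cite{NX2}, building on \cite{dFKX}, introduced the use of the MMP to handle strata of dimension zero. Esterov \cite{Es} has recently handled strata of dimension one for polynomials. This is the closest earlier work, and Proposition \ref{prop:curves} is a relative of his corner theorem. The detection of eigenvalues by periods of residue forms goes back to Malgrange \cite{Ma} and Loeser \cite{Lo}, and the cycles in Proposition \ref{prop:period} are the Leray tubes used in \cite{Es}. The expected link between principal value integrals and cohomology is due to Denef and Jacobs \cite{DJ}. Veys \cite{Ve} proved a vanishing theorem for these integrals on rational surfaces, under a condition on the Euler characteristic, and our regularization extends his treatment of logarithmic poles.

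The paper is organized as follows. Section \ref{sec:zeta} contains preliminaries. In Section \ref{sec:strata} we study the strata that can contribute to a given pole, their periods, and their behaviour under the MMP. Section \ref{sec:surfaces} is devoted to principal value integrals on surfaces. We prove the main theorem in Section \ref{sec:proof} and give examples in Section \ref{sec:examples}.

\section{Motivic zeta functions}\label{sec:zeta}

\subsection{Preliminaries}

\sss We keep the notations $K$, $X$, $n$ and $\omega$ from the introduction. We write $K^a$ for the field of Puiseux series and $\sigma$ for the monodromy operator on $H^n(X\times_K K^a,\C)$. We denote by $\cM=\cM^{\widehat{\mu}}_{\C}$ the equivariant Grothendieck ring of \cite[\S2.2]{HN18}, in which the class $\LL$ of the affine line is inverted. Besides the scissor relations, we only use the following rule: the complement of the zero section in an equivariant line bundle over $Y$ has class $(\LL-1)[Y]$. Our references for singularities of pairs and the MMP are \cite{KM} and \cite{Ko}.

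\sss Fix a regular projective model $\cX$ of $X$ over $\C[\![t]\!]$ whose special fiber $\sum_{i\in I}N_iE_i$ has strict normal crossings. Let $\nu_i-1$ be the order of $\omega\wedge dt/t$ along $E_i$. We set
$$y_i=\LL^{-\nu_i}T^{N_i},\qquad \phi(y)=\frac{(\LL-1)y}{1-y}.$$
Note that $\phi(\LL^{-1})=1$. For $\emptyset\neq J\subset I$, let $E_J^o$ be the set of points that lie on $E_j$ precisely when $j\in J$. Locally along $E_J^o$ we have $t=\varepsilon\prod_{j\in J}x_j^{N_j}$, with $\varepsilon$ a unit and $x_j$ an equation for $E_j$. Extracting a root of $\varepsilon$ of order $\gcd(N_j\,|\,j\in J)$ defines a cover $\wt{E}^o_J$ of $E_J^o$ with an action of $\widehat{\mu}$. By \cite[2.3.3]{HN18},
\begin{equation}\label{eq:snc}
Z_{X,\omega}(T)=\sum_{\emptyset\neq J\subset I}[\wt{E}^o_J](\LL-1)^{|J|-1}\prod_{j\in J}\frac{y_j}{1-y_j}.
\end{equation}

\sss The covers $\wt{E}^o_J$ and the operator $\sigma$ only depend on the reduction of $\cX$ modulo $t^2$. We spread out $\cX$, the divisors $E_i$, and the isomorphism given by $\omega$ between the relative canonical bundle and $\cO(\sum_i(\nu_i+N_i-1)E_i)$. By Greenberg approximation, as in the proof of \cite[3.3.3]{HN18} and in \cite[\S4.2]{NX1}, we may then assume the following. The model $\cX$ is a regular projective scheme over a smooth complex curve $\cC$, the function $t$ is a local parameter at a point $0\in\cC$, and over $\cC\setminus\{0\}$ the family is smooth with relative volume form $\omega$. We make this assumption from now on.

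\subsection{Poles}

\sss Let $q\in\Q$ and $r\geq 0$. Let $M_r\subset \cM[\![T]\!]$ be the $\cM[T]$-module generated by the products of factors $(1-\LL^aT^b)^{-1}$, with $b>0$, in which at most $r$ factors satisfy $a/b=q$. Following \cite[3.2.1]{HN18}, the order of $q$ as a pole is the least $r$ such that $Z_{X,\omega}(T)\in M_r$.

\sss It is convenient to allow more denominators. For a monomial $y=\LL^{-a}T^b$ with $a,b\in\Z$, we put $\alpha(y)=a+qb$. Let $\cA$, resp.~$\cR$, be the ring obtained from $\cM[T^{\pm1}]$ by inverting $1-y$ for all monomials $y$ with $\alpha(y)\neq0$, resp.~$y\neq 1$. Let $\cR_r\subset\cR$ be the $\cA$-module generated by the products of at most $r$ factors $(1-y)^{-1}$.

\begin{lemma}\label{lem:rings}
If the image of $Z_{X,\omega}(T)$ in $\cR$ lies in $\cR_r$, then $Z_{X,\omega}(T)\in M_r$.
\end{lemma}
\begin{proof}
Put $M=\bigcup_s M_s$. Every element of $(M/M_r)[T^{-1}]$ is killed by a power of $1-z$, for some monomial $z\neq1$ with $\alpha(z)=0$. For $c\neq 0$, the element $1-\LL^cz$ acts bijectively on this module, and it is congruent to $1-\LL^c$ modulo $1-z$. Hence $1-\LL^c$ acts bijectively, and $(M/M_r)[T^{-1}]=\cR/\cR_r$. Moreover, $M_r=\cM+TM_r$, so that $T$ acts injectively on $M/M_r$.
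\end{proof}

\section{Resonant strata}\label{sec:strata}

\subsection{Residues}

\sss By a \emph{dlt-model} we mean a normal $\Q$-factorial projective $\cC$-scheme $\cY$, identified with $\cX$ over $\cC\setminus\{0\}$, such that $(\cY,\Delta)$ is dlt, where $\Delta$ is the reduced fiber over $0$. We use the notations $E_i$, $N_i$, $\nu_i$, $y_i$ on every dlt-model. Fix $q\in\Q$ and set $\alpha_i=\alpha(y_i)$. Then, locally over $\cC$,
\begin{equation}\label{eq:K}
K_{\cY}+\Delta\sim_{\Q}\sum_i\alpha_iE_i.
\end{equation}
A \emph{stratum} is a connected component $V$ of an intersection $\bigcap_{j\in J}E_j$. It is normal of codimension $|J|$, and $(\cY,\Delta)$ has strict normal crossings at its generic point. Adjunction gives a dlt pair $(V,B_V)$, and $\lfloor B_V\rfloor$ is cut out by the remaining components of $\Delta$ \cite[\S4.2]{Ko}. We set $V^o=V\setminus\lfloor B_V\rfloor$. We call $V$ \emph{resonant} if $\alpha_j=0$ for all $j\in J$.

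\begin{lemma}\label{lem:local}
Let $V$ be a stratum of codimension $m$, and let $F$ be a prime divisor in $V^o$. Analytically at a general point of $F$, the pair $(\cY,\Delta)$ is the quotient of $(\C^{n+1},\{x_1\cdots x_m=0\})$ by a diagonal action of a group $\mu_r$. The action is free in codimension one, faithful on $x_{m+1}$ and trivial on the later coordinates. The coefficient of $F$ in $B_V$ is $1-1/r$.
\end{lemma}
\begin{proof}
Choose $e>0$ such that the divisors $eE_j$ are Cartier, take $e$-th roots of their local equations, and normalize. This abelian cover is \'etale in codimension one, and thus over the smooth locus of $\cY$. So the pulled back pair is dlt. The inverse image $V'$ of $V$ is cut out by $m$ Cartier divisors. This intersection is Cohen-Macaulay and generically reduced, hence reduced, and therefore normal. Thus $V'$ is smooth over a general point of $F$, and the cover is smooth with normal crossings boundary there. The stabilizer of such a point fixes the divisor above $F$ pointwise and acts generically freely on $V'$. We conclude by diagonalizing its action and applying the Hurwitz formula.
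\end{proof}

\sss \label{sss:residue} Let $V$ be resonant. Put $N=\gcd(N_j\,|\,j\in J)$, $\nu=-qN\in\Z$ and $z=\LL^{-\nu}T^N$, so that $y_j=z^{N_j/N}$ for $j\in J$. Let $\Lambda$ be the group of monomials modulo $z$; the homomorphism $\alpha$ factors through $\Lambda$. Choose equations $x_j$ for the divisors $E_j$ at the generic point of $V$, and set
$$f=\Big(t\prod_j x_j^{-N_j}\Big)\Big|_V,\qquad \theta=\mathrm{Res}_V\Big(\prod_j x_j^{-\nu_j}\cdot\omega\wedge\frac{dt}{t}\Big).$$
Another choice replaces $(f,\theta)$ by $(fh^N,\theta h^\nu)$ for a rational function $h$. So every prime divisor $F$ on a normal birational model of $V$ has well-defined invariants
$$y_F=\LL^{-1-\ord_F\theta}\,T^{\ord_Ff}\in\Lambda,\qquad \alpha_F=\alpha(y_F).$$
For such a model $Y$, we denote by $\pi:\wt{Y}\to Y$ the normalized $\mu_N$-cover defined by $\tau^N=f$; it may be disconnected. The form $\wt{\theta}=\tau^{-\nu}\theta$ on $\wt{Y}$ does not depend on the $x_j$. If $\pi$ has ramification index $e$ over $F$, then $\wt\theta$ has order $e\alpha_F-1$ along the divisors above $F$.

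\sss \label{sss:standard} If $F\subset V$ is a component of $V\cap E_i$ with $i\notin J$, then $y_F=y_i$. If $F$ and $r$ are as in Lemma \ref{lem:local}, then computing $f$ and $\theta$ on the smooth chart gives
$$y_F^{\,r}=\LL^{-1}\quad\text{in }\Lambda.$$
This relation means that $r(1+\ord_F\theta,\ord_Ff)=(1,0)+c(\nu,N)$ for an integer $c$, which is necessarily prime to $r$. It follows that $\alpha_F=1/r$ and that $\pi$ has ramification index $r$ over $F$. Hence $\wt\theta$ is a volume form on the smooth locus of $\wt{V}^o=\pi^{-1}(V^o)$.

\subsection{Relation with Hodge theory}

\sss We identify $H^n(X\times_KK^a,\C)$ with the cohomology of a nearby fiber $\cX_t$. The weight filtration $W_\bullet$ of its limit mixed Hodge structure is the monodromy filtration centered at $n$ \cite{St,Sa}.

\begin{definition}
A \emph{cycle of type $(q,m)$} is a flat multivalued family of classes $\gamma_t\in H_n(\cX_t,\C)$ that annihilates $W_{n+m-2}$, such that $t^q\gamma_t$ is single-valued and $t^q\int_{\gamma_t}\omega$ has a finite non-zero limit as $t\to0$.
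\end{definition}

\begin{lemma}\label{lem:count}
Let $\lambda$ be a root of unity and let $m\geq1$. Consider the rational numbers $q$ with $\exp(2\pi iq)=\lambda$ for which a cycle of type $(q,m)$ exists. Their number is at most the number of Jordan blocks of $\sigma$ with eigenvalue $\lambda$ and size at least $m$.
\end{lemma}
\begin{proof}
These cycles are linearly independent, because their periods have different orders of growth. They are eigenvectors for the dual of $\sigma$, with a common eigenvalue $\lambda^{\pm1}$. The sign is irrelevant, since $\sigma$ is defined over $\Q$. A Jordan block of size $b$ contributes one dual eigenvector, which detects its top weight $n+b-1$. This eigenvector annihilates $W_{n+m-2}$ if and only if $b\geq m$.
\end{proof}

\begin{prop}\label{prop:period}
Let $V$ be a resonant stratum of codimension $m$ in a dlt-model. There is an open subset $U\subset V^o$, with complement of codimension at least two and with $\wt{U}=\pi^{-1}(U)$ smooth, that has the following property. If the de Rham class of $\wt\theta$ on $\wt{U}$ is non-zero, then there exists a cycle of type $(q,m)$.
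\end{prop}
\begin{proof}
We choose $U$ such that each of its points has a chart as in Lemma \ref{lem:local}, possibly with $r=1$. Put $d=\sum_{j\in J}N_j$ and make the base change $t=u^d$. Let $g_j$ be a local equation for a Cartier multiple $eE_j$. We blow up the ideals $(g_j,u^e)$, normalize, and consider the open subset where all $g_j/u^e$ are units. Let $P$ be the part of its special fiber that lies over $U$.

In a chart with $t=\varepsilon\prod x_j^{N_j}$, this amounts to the substitution $x_j=u\xi_j$ with $\xi_j\in\Gm$. We obtain the quotient by $\mu_r$ of the hypersurface $\varepsilon\prod\xi_j^{N_j}=1$, which is smooth over the $u$-line near $u=0$. At a fixed point of the chart, the group $\mu_r$ acts faithfully on $\tau=\prod\xi_j^{-N_j/N}$, because $\pi$ has ramification index $r$. So the action is free, our family is smooth along $P$, and $\tau$ makes $P$ into a torsor over $\wt U$ under a torus of dimension $m-1$. In the same coordinates we see that $u^{qd}\omega$ extends to a relative volume form along $P$. Its integral along the fibers of $P\to\wt U$ is a non-zero constant multiple of $\wt\theta$.

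Choose a cycle in $\wt U$ on which $\wt\theta$ has a non-zero integral, and take its inverse image in the compact torus bundle inside $P$. By smoothness, this $n$-cycle extends to a single-valued family $\gamma_u$ for small $u$, and $u^{qd}\int_{\gamma_u}\omega$ has a non-zero limit. Pairing with $\gamma_u$ factors through
$$H^n(\cX_t)\longrightarrow H^n(P)\longrightarrow H^{n+1-m}(\wt U)(1-m).$$
The first map is the restriction of nearby cycles to $P$, and the second is integration along the fibers. Both are morphisms of mixed Hodge structures \cite{Sa}. The target has weights at least $n+m-1$, because $\wt U$ is smooth. Thus $\gamma_u$ annihilates $W_{n+m-2}$, and $\sum_{\zeta\in\mu_d}\zeta^{qd}\gamma_{\zeta u}$ is a cycle of type $(q,m)$.
\end{proof}

\subsection{The Minimal Model Program}\label{ss:mmp}

\sss \label{sss:mmp} The largest pole of $Z_{X,\omega}(T)$ is $q_0=-\min_i \nu_i/N_i$ \cite[3.2.3]{HN18}. \emph{Until the end of Section \ref{ss:leading}, we assume that $q<q_0$.} The divisor $\sum(\nu_i+q_0N_i)E_i$ is effective, and its support is strictly contained in the special fiber. By \eqref{eq:K} and \cite[1.8]{Bi}, the $(K_{\cX}+\Delta)$-MMP over $\cC$ with ample scaling terminates and contracts this divisor. We fix such a sequence of dlt-models
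$$\cX=\cY_0\dashrightarrow\cY_1\dashrightarrow\cdots\dashrightarrow\cY_l,$$
and we denote by $\rho_k$ the extremal contraction on $\cY_k$. The strata of $\cY_{k+1}$ are the birational transforms of the strata of $\cY_k$ that are not contained in the exceptional locus of $\rho_k$. Since $\cY_l$ has no resonant strata, every resonant stratum of $\cX$ has a \emph{last model} $\cY_k$, on which it lies in the exceptional locus of $\rho_k$.

\begin{lemma}\label{lem:last}
If $\cY_k$ is the last model of a resonant stratum $V$, then $\dim\rho_k(V)<\dim V$. In particular, there are no resonant strata of dimension zero.
\end{lemma}
\begin{proof}
A component $E_i$ that is negative on the extremal ray contains the exceptional locus. It therefore contains $V$, so that $\alpha_i=0$. By \eqref{eq:K}, some component $E_0$ with $\alpha_0<0$ is positive on the ray. It meets every fiber of $\rho_k$ over $\rho_k(V)$. Among the strata that meet a given fiber there is a unique minimal one, by \cite[6.6]{Am} or \cite[Prop.~25]{dFKX}. Hence $V\cap E_0$ surjects onto $\rho_k(V)$, whereas $V\not\subset E_0$.
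\end{proof}

\sss Let $C$ be a resonant stratum of $\cX$ of dimension one, with index set $J$. For a point $p\in C$ we put $y_p=y_i$ if $p$ lies on a component $E_i$ with $i\notin J$, and $y_p=\LL^{-1}$ otherwise. By Lemma \ref{lem:last}, we have $\alpha(y_p)\neq0$.

\begin{prop}\label{prop:curves}
The curve $C$ is isomorphic to $\PP^1$. It has two distinct points $p_-,p_+$, with $\alpha(y_{p_-})<0$, such that at every other point $p$ the last model of $C$ has strict normal crossings, with components $E_j$, $j\in J$. Let $x_j$ and $x'_j$ be equations for $E_j$ at such a point $p$ on $\cX$ and on the last model, respectively, and set
$$c_{pj}=\ord_p\big((x_j'/x_j)|_C\big),\qquad e_j=-(E_j\cdot C)_{\cX}-\sum_{p\neq p_\pm}c_{pj}.$$
Then we have the equalities of monomials
$$\LL y_p=\prod_{j\in J}y_j^{c_{pj}}\quad(p\neq p_\pm),\qquad y_{p_+}y_{p_-}=\prod_{j\in J}y_j^{e_j}.$$
\end{prop}
\begin{proof}
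On its last model, $C$ is contracted, so that $\deg(K_C+B_C)<0$. By \eqref{eq:K}, it meets a component $E_i$ with $\alpha_i<0$ at some point $p_-$. All non-zero coefficients of $B_C$ are at least $1/2$. Thus $C\cong\PP^1$ and $B_C=p_-+(1-1/r)p_+$ for some $r\geq1$; if $r=1$ we choose $p_+$ arbitrarily. The assertion about the other points follows from Lemma \ref{lem:local}.

Almost all $c_{pj}$ vanish, since the two models agree at the generic point of $C$. If $f'$ and $\theta'$ are computed from the $x_j'$, then they have order zero at $p$. Since $f=f'\prod(x'_j/x_j)^{N_j}$ and $\theta=\theta'\prod(x'_j/x_j)^{\nu_j}$, we get the first equality. The relation $\sum N_iE_i\cdot C=0$ and the adjunction formula on $\cX$ give $\prod_{p\in C}(\LL y_p)=\LL^2\prod_jy_j^{-E_j\cdot C}$, which implies the second.
\end{proof}

\section{Principal value integrals on surfaces}\label{sec:surfaces}

Throughout this section we fix a resonant stratum $S$ of dimension two, and we use the notations of \eqref{sss:residue}. All surfaces $Y$ are normal projective birational models of $S$. We set $\cB=\cA/(1-z)$. The elements $y$ of $\Lambda$ define units in $\cB$, and $\phi(y)\in\cB$ is defined whenever $\alpha(y)\neq0$. A curve $C$ on $Y$ is called \emph{polar} if $\alpha_C=0$.

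\subsection{Definitions}

\sss \label{sss:pairs} Consider a smooth surface $Y$ with a reduced strict normal crossings divisor $G$ such that $y_F=\LL^{-1}$ for all curves $F\not\subset G$. The \emph{valency} of a component $C$ of $G$ is the number of nodes of $G$ on $C$. For $p\in C$ we put $y_p=y_F$ if another component $F$ passes through $p$, and $y_p=\LL^{-1}$ otherwise. If $C\cong\PP^1$, then adjunction gives
\begin{equation}\label{eq:adj}
\prod_{p\in C}(\LL y_p)=\LL^2y_C^{-C^2}.
\end{equation}
Suppose that $C$ also appears on a second such pair, and let $x$ and $x'$ be its local equations at $p$ on the two surfaces. As in the proof of Proposition \ref{prop:curves}, we have
\begin{equation}\label{eq:transport}
y'_p=y_p\,y_C^{\ord_p((x/x')|_C)}.
\end{equation}
So the class $\overline{y}_p$ of $y_p$ in $\Lambda/\langle y_C\rangle$ does not depend on the surface.

\begin{definition}
The pair $(Y,G)$ is a \emph{configuration} if its polar components are pairwise disjoint rational curves, and each of them has two points $p_\pm$ outside of which $\overline{y}_p=\LL^{-1}$. We write $y_\pm=y_{p_\pm}$. By \eqref{eq:adj} we have $\overline y_+\overline y_-=1$, and we label the points so that $\alpha(y_-)<0$. A polar component $C$ is \emph{twisted} if $\overline{y}_+\neq\LL^{-1}$. A \emph{framing} of $C$ consists of the points $p_\pm$ and of integers $c_p$ for $p\neq p_\pm$, almost all zero, such that $\LL y_p=y_C^{c_p}$.
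\end{definition}

We transport framings from one configuration to another by means of \eqref{eq:transport}. If $C$ is twisted, then $p_+$ and $p_-$ are uniquely determined, and both are nodes of $G$.

\sss We would like to define $I(Y,G)$ as the sum of the terms $[\pi^{-1}H]\prod_{F\supset H}\phi(y_F)$, where $H$ runs through the locally closed strata of $(Y,G)$, including $Y\setminus G$, and $F$ through the components of $G$. The terms on a polar component $C$ are undefined. The cover of $C\setminus\{p_\pm\}$ is a punctured equivariant line bundle over $\pi^{-1}p_-\cong\pi^{-1}p_+$. So these terms formally add up to $\phi(y_C)\Phi_C$, where
\begin{equation}\label{eq:Phi}
\Phi_C=[\pi^{-1}p_-]\frac{(\LL-1)(1-y_+y_-)}{(1-y_+)(1-y_-)}-\sum_{p\neq p_\pm}[\pi^{-1}p]\frac{1-\LL y_p}{1-y_p}.
\end{equation}
A framing tells us how to divide $\Phi_C$ by $1-y_C$. Put $e=-C^2-\sum c_p$, so that $y_+y_-=y_C^e$. For $c\in\Z$, let $\langle c\rangle_y$ be the value at $y$ of the Laurent polynomial $(1-\xi^c)/(1-\xi)$. We set
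\begin{equation}\label{eq:IC}
I_C=(\LL-1)y_C\bigg([\pi^{-1}p_-]\frac{(\LL-1)\langle e\rangle_{y_C}}{(1-y_+)(1-y_-)}-\sum_{p\neq p_\pm}[\pi^{-1}p]\frac{\langle c_p\rangle_{y_C}}{1-y_p}\bigg).
\end{equation}
For a configuration whose polar components are framed, we define
$$I(Y,G)=\sum_H[\pi^{-1}H]\prod_{F\supset H}\phi(y_F)+\sum_{C\text{ polar}}I_C\quad\in\cB,$$
where $H$ now runs through the strata that do not lie on a polar component.

\begin{lemma}\label{lem:blowup}
The element $I(Y,G)$ does not change under the following operations:
\begin{enumerate}
\item adding a curve to $G$, provided that $G$ keeps strict normal crossings;
\item blowing up a point and adding the exceptional curve to $G$, where the old framings are transported and a new polar curve gets the zero framing;
\item changing the framing of an untwisted polar component.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $\phi(\LL^{-1})=1$. For the other parts, we introduce indeterminates $\xi,\xi_-$ and put $\xi_+=\xi^e/\xi_-$ and $\xi_p=\LL^{-1}\xi^{c_p}$. Then $I_C$ is obtained by writing $\phi(y_C)\Phi_C$ in these variables, cancelling the non-zero-divisor $1-\xi$, and substituting $(\xi,\xi_-)=(y_C,y_-)$.

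(2) Let $y,y'$ be the invariants of the branches of $G$ at the center $p$, with the value $\LL^{-1}$ for a missing branch. The exceptional curve has invariant $yy'$, and the claim reduces to $[\pi^{-1}p]$ times the identity
$$\phi(y)\phi(y')=\phi(yy')\big(\LL-1+\phi(y)+\phi(y')\big).$$
If $p$ lies on a polar component, we apply this identity before substituting for $\xi$ and $\xi_-$. If the exceptional curve is polar, then it has $e=1$, and \eqref{eq:IC} equals $[\pi^{-1}p]\phi(y)\phi(y')$.

(3) All fibers of $\pi$ over $C$ are now isomorphic. Write $y_+=\LL^{-1}y_C^{c_+}$ and specialize $\xi_-$ to $\LL\xi^{e-c_+}$. Then $\Phi_C$ becomes the class of a fiber times
$$\LL+1+\sum_{p\in C}\big(\phi(\xi_p)-1\big),$$
in which $p_+$ plays no special role. It remains to compare the exponents $c_p$ and $c_p+o$ at one point $p\neq p_-$, where $y_C^o=1$. This multiplies $\xi_p$ by $\xi^o$ and $\xi_-$ by $\xi^{-o}$. The displayed sum changes by $(\LL-1)(\xi^o-1)\Psi(\xi)$, where
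$$\Psi(\xi)=\frac{\xi_p}{(1-\xi_p)(1-\xi_p\xi^o)}-\frac{\xi_-\xi^{-o}}{(1-\xi_-)(1-\xi_-\xi^{-o})}.$$
So $I_C$ changes by a multiple of $\langle o\rangle_{y_C}\Psi(y_C)$. This product vanishes, because $1-y_C$ kills $\langle o\rangle_{y_C}$ and $\Psi(1)=\LL^{-1}(1-\LL^{-1})^{-2}-\LL(1-\LL)^{-2}=0$.
\end{proof}

\sss \label{sss:clean} Fix a finite set $\cF$ of framed polar curves, possibly empty. We only consider surfaces on which all members of $\cF$ appear. We call a configuration \emph{clean} if every twisted polar component outside $\cF$ has valency two. We give these components the zero framing. Then $I(Y,G)$ is well-defined, by Lemma \ref{lem:blowup}(3). Blowing up a node preserves cleanness.

Let $(Y,G)$ be as in \eqref{sss:pairs}. We say that $(Y',G')$ \emph{dominates} $(Y,G)$ if $Y'\to Y$ is a morphism and $G'$ contains the exceptional curves and the inverse image of $G$. \emph{If $(Y',G')$ is a clean configuration, then so is $(Y,G)$, and $I(Y',G')=I(Y,G)$.} Indeed, factor $Y'\to Y$ into blow-ups. A pair of intersecting polar components would leave such a pair on $Y'$. Valencies do not decrease along the factorization, so that a twisted component outside $\cF$ has valency two throughout and is only blown up at $p_\pm$. The equality now follows from Lemma \ref{lem:blowup}.

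\begin{lemma}\label{lem:ruled}
Let $\cF=\emptyset$, let $(Y,G)$ be clean, and let $Y\to Q$ be a morphism to a smooth curve with general fiber $\PP^1$. Assume that the horizontal part of $G$ consists of at most two sections, which are not polar. Assume also that $G$ contains the singular fibers, and the fibers in which the two sections meet. Then $I(Y,G)=0$.
\end{lemma}
\begin{proof}
Every singular fiber contains a $(-1)$-curve of valency at most two. Indeed, a $(-1)$-curve of multiplicity at least two meets no section and at most two components of the fiber. One of multiplicity one meets a single component of the fiber; in that case the fiber contains a second $(-1)$-curve, and they cannot both meet two sections. By \eqref{sss:clean} we may contract such curves until all fibers are smooth. The sections are then disjoint.

Let $y_\pm$ be the invariants of the sections, with the value $\LL^{-1}$ for a missing one. Adjunction on a general fiber gives $y_+y_-=1$. After adding finitely many fibers to $G$, the rest of $Y$ is a product $Q^o\times\PP^1$ with sections at $0$ and $\infty$. We may assume that on this product, up to an $N$-th power, $f$ is a unit on $Q^o$ times a power of the coordinate on $\PP^1$. The cover of $Q^o\times\Gm$ is then a punctured equivariant line bundle over the cover of either section. Thus $Q^o\times\PP^1$ contributes a multiple of
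$$\LL-1+\phi(y_+)+\phi(y_-)=\frac{(\LL-1)(1-y_+y_-)}{(1-y_+)(1-y_-)}=0.$$
The same holds for each non-polar fiber in $G$. A polar fiber $C$, with the zero framing, has $e=-C^2=0$, so that $I_C=0$.
\end{proof}

\subsection{Exact pairs}

\sss \label{sss:adm} Let $(Y,B)$ be a dlt surface pair, and put $D=\lfloor B\rfloor$ and $Y^o=Y\setminus D$. We call the pair \emph{admissible} if every curve $F\not\subset D$ has coefficient $1-1/r$ in $B$ for an integer $r\geq1$ with $y_F^{\,r}=\LL^{-1}$. Writing $\wt D$ for the reduced inverse image of $D$, we find as in \eqref{sss:standard} that
$$\Div(\theta)+q\,\Div(f)+B=\sum_{F\subset D}\alpha_FF,\qquad K_{\wt Y}+\wt D=\pi^*(K_Y+B).$$
For a divisor $F$ centered in $Y^o$, the number $\alpha_F$ is therefore the log discrepancy of $(Y,B)$, and it is positive. Moreover, $\wt Y$ has quotient singularities, and $\wt\theta$ is a holomorphic form on the orbifold $\wt{Y}^o$. We call $(Y,B)$ \emph{exact} if the class of $\wt\theta$ in $H^2(\wt Y^o,\C)$ vanishes. This may be tested after removing finitely many points, since $\wt Y^o$ is a rational homology manifold.

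We call $(Y,B)$ \emph{clean} if its minimal log resolution is a clean configuration. Here the divisor $G$ consists of the exceptional curves and the strict transform of the support of $B$. In that case we denote the integral of this configuration by $I(Y,B)$.

\sss \label{sss:chain} We recall the local structure of $(Y,B)$ at a point $x\in D$; see \cite[\S3.3]{Ko}. Either $x$ is a smooth point of $Y$ at which $B=D$ has a node, or the pair is plt at $x$. In the second case it is a cyclic quotient of $(\C^2,\{x_1=0\}+(1-1/r)\{x_2=0\})$ for some $r\geq 1$. On the minimal log resolution, $G$ is then a chain near the fiber over $x$, starting with $D$. By \eqref{eq:adj}, the subgroup of $\Lambda$ generated by the invariants of the two branches is the same at all nodes of this chain. Looking at the far end, we see that \emph{this subgroup contains $\LL$}. This property persists at all nodes over $x$ after further blow-ups. In particular, two polar curves never meet over $x$.

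\begin{prop}\label{prop:key}
Let $(Y,B)$ be admissible, clean and exact. Let $h:Y\to Q$ be a $(K_Y+B)$-negative extremal contraction with $\dim Q\geq1$, and let $\Gamma$ be a one-dimensional fiber, with its reduced structure. Then the minimal log resolution of $(Y,B+\Gamma)$ is a clean configuration.
\end{prop}
\begin{proof}
The curve $\Gamma$ is irreducible, and we may assume that it is not contained in the support of $B$. Let $\wt h$ be the morphism with connected fibers in the Stein factorization of $h\circ\pi$. Since $-(K_{\wt Y}+\wt D)$ is $\wt h$-ample, Kawamata-Viehweg vanishing gives
$$R^1\wt h_*\cO_{\wt Y}=R^1\wt h_*\cO_{\wt Y}(-\wt D)=0.$$
Hence every component of $\pi^{-1}\Gamma$ is a smooth rational curve that meets $\wt D$ in at most one point. Likewise, $\Gamma$ meets $D$ in at most one point. Since $(K_Y+B)\cdot\Gamma<0$, it does meet a component of $D$ with $\alpha<0$, at a point $x$. This point is not a node of $D$. Otherwise, on the minimal resolution of $Y$, the strict transform of $\Gamma$ would have intersection number at least $2$ with the effective crepant boundary. It has non-positive self-intersection, and thus canonical degree at least $-2$; this contradicts $(K_Y+B)\cdot\Gamma<0$.

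Start from the minimal log resolution of $(Y,B)$, and blow up until $\Gamma$ can be added to the divisor. Only points over $x$ can lie on a polar curve or create one, and a new polar curve has valency at most two. So if the proposition fails, we reach a surface $Y'$ with a twisted polar curve $C$ over $x$, of valency two, such that $\Gamma$ passes through a point $p\in C\setminus\{p_\pm\}$. We will construct a non-zero period of $\wt\theta$.

By \eqref{sss:chain}, we have $\overline y_+^{\,k}=\LL^{-1}$ for an integer $k$. Then $\alpha(y_+)=1/k$, and $k\geq2$ because $C$ is twisted. The surface $\wt Y'$ is smooth over $C\setminus\{p_\pm\}$. Let $\wt C$ be a connected component of the inverse image of this open curve, and let $s$ be a coordinate on $C$ with divisor $p_+-p_-$. The form $\wt\theta$ has a simple pole along $\wt C$, and its residue is $du$, where $u$ is a non-zero constant multiple of $s^{1/k}$. Thus $\wt C$ contains points $p_1,p_2$ over $p$ with $u(p_1)\neq u(p_2)$.

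Choose a branch of the inverse image of $\Gamma$ at $p_1$, and move it to $p_2$ by a deck transformation. The two branches have the same intersection number $b>0$ with $\wt C$. They lie on components $\Gamma_1,\Gamma_2$ of $\pi^{-1}\Gamma$. Let $\ell_j$ be a small loop around $p_j$ in $\Gamma_j$. By the first paragraph, $\ell_j$ bounds a disk in $\Gamma_j\cap\wt Y^o$, and $\wt\theta$ vanishes on this disk.

Now take a thin neighbourhood in $\wt Y'$ of a simple path from $p_1$ to $p_2$ in $\wt C$, with coordinates $(u,v)$ such that $\wt C=\{v=0\}$. There we can write $\wt\theta=\pm d(g\,dv/v)$ with $g$ holomorphic and $g(u,0)=u$. Both loops wind $b$ times around $\wt C$, so that they bound a cylinder in the complement of $\wt C$. The cylinder and the two disks form a cycle in $\wt Y^o$. By Stokes' theorem, its period is
$$\pm\Big(\int_{\ell_1}g\frac{dv}{v}-\int_{\ell_2}g\frac{dv}{v}\Big)=\pm2\pi i\,b\,\big(u(p_1)-u(p_2)\big)\neq0.$$
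This contradicts exactness.
\end{proof}

\begin{cor}\label{cor:contract}
If, in addition, $h$ is birational and contracts no member of $\cF$, then $(Q,h_*B)$ is admissible, clean and exact, and $I(Q,h_*B)=I(Y,B)$.
\end{cor}
\begin{proof}
Admissibility is clear. The complement of a finite set in $Q^o$ is open in $Y^o$, which gives exactness. The clean configuration in Proposition \ref{prop:key} dominates the minimal log resolutions of both pairs, so that \eqref{sss:clean} applies.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanish}
Let $\cF=\emptyset$, and let $(Y,B)$ be admissible, clean and exact. If $K_Y+B$ is not pseudo-effective, then $I(Y,B)=0$.
\end{theorem}
\begin{proof}
By Corollary \ref{cor:contract}, we may run the MMP and assume that there is a Mori fiber space $h:Y\to Q$. By \eqref{sss:adm}, some component of $D$ with $\alpha<0$ dominates $Q$.

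\emph{Case 1: $Q$ is a curve.} The degree of $B$ on a general fiber is less than $2$. So the horizontal part of $B$ consists of one section in $D$ and at most one section with fractional coefficient. Neither is polar. By Proposition \ref{prop:key}, we can add any finite set of fibers to $B$ and still get a clean configuration. Lemma \ref{lem:ruled} then gives $I(Y,B)=0$.

\emph{Case 2: $Q$ is a point and $D$ is reducible.} The surface $Y$ is rational of Picard number one, so that any two curves meet. By adjunction, a component of $D$ contains at most one node of $D$. Thus $D=D_1+D_2$, with a single node. Suitable multiples of $D_1$ and $D_2$ span a pencil, which is resolved by repeatedly blowing up nodes. Adding the exceptional curves to the boundary, we get a crepant pair that is admissible, clean and exact, with the same integral. Its log canonical divisor is negative on the general member of the pencil. The MMP over the base of the pencil brings us back to Case 1.

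\emph{Case 3: $Q$ is a point and $D$ is irreducible.} Now $\wt D$ is ample, $(\wt Y,\wt D)$ is plt, and $\Div(\wt\theta)=-(a+1)\wt D$ for an integer $a>0$. The orbifold $\wt Y^o$ is affine. By exactness and the algebraic de Rham theorem, we have $\wt\theta=d\eta$ for a reflexive algebraic one-form $\eta$ on $\wt Y^o$. It is a section of $\Omega^1(\log\wt D)(j\wt D)$, in the orbifold sense, for some $j\geq a$.

Suppose that $j>a$. In an orbifold chart with $\wt D=\{x_1=0\}$, write
$$\eta=x_1^{-j}\Big(g_1\frac{dx_1}{x_1}+g_2\,dx_2\Big).$$
The bound on the pole of $d\eta$ says that $jg_2+\partial g_1/\partial x_2$ vanishes along $\wt D$. Hence $\eta+j^{-1}d(x_1^{-j}g_1)$ is a section of $\Omega^1(\log\wt D)((j-1)\wt D)$. The functions $x_1^{-j}g_1$ define a global section of $\cO(j\wt D)/\cO((j-1)\wt D)$. It lifts to $\cO(j\wt D)$, because $H^1(\wt Y,\cO((j-1)\wt D))=0$ by Kawamata-Viehweg vanishing. So we can lower $j$ by adding an exact form to $\eta$, and we may assume that $j=a$.

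The vector field $v$ defined by $\iota_v\wt\theta=\eta$ is then regular on $\wt Y$ and tangent to $\wt D$, and it satisfies $L_v\wt\theta=\wt\theta$. Since $\wt\theta$ is an eigenform for $\mu_N$, we can make $v$ invariant by averaging. Consider the identity component of the group of automorphisms of $(\wt Y,\wt D)$ that commute with $\mu_N$. This is a linear algebraic group, and it acts on $\wt\theta$ through a character whose derivative along $v$ is $1$. It therefore contains a copy of $\Gm$ that acts on $\wt\theta$ with non-zero weight. This action descends to $(Y,B)$.

Choose an equivariant log resolution $(Y',G)$ on which the closures of the general orbits are the fibers of a morphism to a curve, and include the singular fibers in $G$. All components of $G$ are invariant. A polar component cannot be fixed pointwise, since the residue of $\wt\theta$ above it would then have weight zero. So the polar components are orbit closures, and they have valency at most two. It follows that $(Y',G)$ is clean. Its horizontal components are fixed pointwise. Hence they are not polar, and they are among the two disjoint sections formed by the sources and the sinks of the general orbits. We conclude by Lemma \ref{lem:ruled} and \eqref{sss:clean}.
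\end{proof}

\section{Poles of high order}\label{sec:proof}

\subsection{The leading coefficient}\label{ss:leading}

\sss \label{sss:frame} We return to the situation of \eqref{sss:mmp}. Let $S$ be a resonant surface in $\cX$, with index set $J(S)$ of cardinality $n-1$. The polar components of $B_S$ are the resonant curves $C$ contained in $S$. They are pairwise disjoint, by Lemma \ref{lem:last}. If $C$ has index set $J(S)\cup\{j\}$, we frame it by the integers $c_{pj}$ of Proposition \ref{prop:curves}. This makes $(S,B_S)$ into a configuration with framed polar components. Note that $\cB$ is the quotient of $\cA$ by the ideal generated by the elements $1-y_i$ with $i\in J(S)$, because the integers $N_i/N$ have no common factor.

\begin{prop}\label{prop:leading}
For every resonant surface $S$, there is a lift $R_S\in\cA$ of $I(S,B_S)$ such that
$$(\LL-1)Z_{X,\omega}(T)\equiv\sum_SR_S\prod_{i\in J(S)}\phi(y_i)\pmod{\cR_{n-2}}.$$
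In particular, $Z_{X,\omega}(T)\in\cR_{n-1}$.
\end{prop}
\begin{proof}
We split \eqref{eq:snc} according to the connected components of the sets $E_J^o$. The terms with at most $n-2$ resonant indices lie in $\cR_{n-2}$, and no term has $n+1$ resonant indices. A term with $n-1$ resonant indices belongs to a unique resonant surface. These terms account for the first sum in the definition of $I(S,B_S)$.

A term with $n$ resonant indices belongs to a unique resonant curve $C$. If $J$ is the index set of $C$, these terms add up to $\Phi_C\prod_{j\in J}\phi(y_j)$. Here $\Phi_C$ is given by \eqref{eq:Phi}, now read in $\cA$. By Proposition \ref{prop:curves}, the numerators $1-y_+y_-$ and $1-\LL y_p$ are of the form $1-\prod_jy_j^{c_j}$. We order $J$ and expand them as
$$1-\prod_{j\in J}y_j^{c_j}=\sum_{j\in J}(1-y_j)\langle c_j\rangle_{y_j}\prod_{i<j}y_i^{c_i}.$$
In the $j$-th summand, the factor $1-y_j$ cancels the denominator of $\phi(y_j)$. We assign this summand to the resonant surface $S\supset C$ with index set $J\setminus\{j\}$. The self-intersection of $C$ on $S$ is $E_j\cdot C$. So the coefficient of $\prod_{i\neq j}\phi(y_i)$ in this summand reduces to \eqref{eq:IC} in $\cB$. The last assertion follows because $\LL-1$ is a unit in $\cA$.
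\end{proof}

\begin{prop}\label{prop:zero}
If there is no cycle of type $(q,n-1)$, then $I(S,B_S)=0$ for every resonant surface $S$.
\end{prop}
\begin{proof}
As long as $S$ survives, let $(S_k,B_k)$ be the corresponding stratum of $\cY_k$, with its boundary. This pair is admissible by \eqref{sss:standard}, and exact by Proposition \ref{prop:period}. Let $\cF_k$ be the set of resonant curves on $S_k$, with the framings of \eqref{sss:frame}. These are all the polar curves on $S_k$. By \eqref{sss:adm} and \eqref{sss:chain}, the pair $(S_k,B_k)$ is clean with respect to $\cF_k$. We denote its integral by $I_k$.

Suppose that $\cY_k$ is the last model of a curve $C\in\cF_k$. By Proposition \ref{prop:curves}, on the minimal log resolution of $(S_k,B_k)$ the curve $C$ meets the other components only at $p_\pm$, and its framing is zero. So we can remove $C$ from $\cF_k$ without affecting cleanness or the value of $I_k$.

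If $\cY_k$ is the last model of $S$, this applies to all members of $\cF_k$. By Lemma \ref{lem:last}, the surface $S_k$ is covered by $(K_{S_k}+B_k)$-negative curves. Theorem \ref{thm:vanish} then gives $I_k=0$.

It remains to show that $I_k=I_{k+1}$ if $S$ survives on $\cY_{k+1}$. We compute both sides with respect to $\cF_{k+1}$. Let $S'$ be the normalization of $\rho_k(S_k)$. We have birational morphisms
$$S_k\xrightarrow{\ h\ }S'\xleftarrow{\ g\ }S_{k+1},$$
which contract no member of $\cF_{k+1}$, such that $-(K_{S_k}+B_k)$ is $h$-ample and $K_{S_{k+1}}+B_{k+1}$ is $g$-ample. Put $B'=h_*B_k$. The morphism $h$ is a composition of negative extremal contractions. By Corollary \ref{cor:contract}, the pair $(S',B')$ is clean and $I(S',B')=I_k$.

On a common resolution of $\cY_k$ and $\cY_{k+1}$, the pullback of the first log canonical divisor exceeds that of the second by an effective divisor \cite[3.38]{KM}, which vanishes over the generic point of $S$. Restricting to $S$, we get $g_*B_{k+1}\leq B'$. By the negativity lemma for $g$, every $g$-exceptional curve now has log discrepancy strictly less than $1$ with respect to $(S',B')$. Such a divisor is reached from the minimal log resolution of $(S',B')$ by blowing up nodes only. Indeed, the crepant boundary has coefficients at most $1$, so that all divisors centered at any other point have log discrepancy at least $1$. We thus find a clean configuration that contains all curves of $S_{k+1}$. It dominates the minimal log resolutions of $(S',B')$ and $(S_{k+1},B_{k+1})$. By \eqref{sss:clean}, we have $I_{k+1}=I(S',B')=I_k$.
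\end{proof}

\subsection{Proof of the Monodromy Property for poles of high order}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth, projective and geometrically connected $K$-variety of dimension $n\geq2$, and let $\omega$ be a volume form on $X$.
\begin{enumerate}
\item Every pole of $Z_{X,\omega}(T)$ other than the largest has order at most $n-1$.
\item Let $\lambda$ be a root of unity. The number of poles $q$ of order at least $n-1$ with $\exp(2\pi iq)=\lambda$ is at most the number of Jordan blocks of $\sigma$ on $H^n(X\times_KK^a,\C)$ with eigenvalue $\lambda$ and size at least $n-1$.
\end{enumerate}
In particular, $\exp(2\pi iq)$ is a monodromy eigenvalue for every pole $q$ of order at least $n-1$.
\end{theorem}
\begin{proof}
Part (1) follows from Proposition \ref{prop:leading} and Lemma \ref{lem:rings}. For part (2) it suffices, by Lemma \ref{lem:count}, to find a cycle of type $(q,n-1)$ for every pole $q$ of order at least $n-1$.

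Suppose that $q<q_0$ and that no such cycle exists. By Proposition \ref{prop:zero}, each $R_S$ lies in the ideal generated by the elements $1-y_i$ with $i\in J(S)$. Then $Z_{X,\omega}(T)\in\cR_{n-2}$ by Proposition \ref{prop:leading}. By Lemma \ref{lem:rings}, the order of $q$ is at most $n-2$, a contradiction.

Now let $q=q_0$. By \cite[3.2.3]{HN18}, its order $m$ is the maximal codimension of a resonant stratum $V$ of $\cX$. For such a stratum, all components of $B_V$ have $\alpha>0$. Hence $\alpha_F>0$ for every divisor $F$ over $V$, and $\wt\theta$ extends to a non-zero holomorphic form of top degree on a smooth compactification of $\wt V^o$. By Hodge theory, its class is non-zero on every dense open subset. Proposition \ref{prop:period} yields a cycle of type $(q,m)$, which is also of type $(q,n-1)$ because $m\geq n-1$.
\end{proof}

\begin{cor}
Every Calabi-Yau surface over $K$ satisfies the Monodromy Property of \cite[2.3.5]{HN18}. If $X$ is a projective Calabi-Yau threefold, then for every multiple pole $q$ of $Z_{X,\omega}(T)$, the operator $\sigma$ has a non-trivial Jordan block with eigenvalue $\exp(2\pi iq)$.
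\end{cor}
\begin{proof}
Only one point needs comment: the definition in \cite{HN18} asks for a single expression of $Z_{X,\omega}(T)$ in which all denominators correspond to eigenvalues. Let $M'$ be the ring generated over $\cM[T]$ by the fractions $(1-\LL^aT^b)^{-1}$ such that $a/b$ is a pole. Let $\mathfrak a$ be the ideal of elements of $M'$ that multiply $Z_{X,\omega}(T)$ into $M'$. Suppose that $\mathfrak a$ lies in a prime ideal $\mathfrak p$. By \eqref{eq:snc}, $\mathfrak p$ contains some $1-\LL^aT^b$, and $a/b$ is not a pole. So $Z_{X,\omega}(T)$ can be written without denominators of slope $a/b$, and $\mathfrak p$ contains a second such binomial, of a different slope. Then $\LL$ and $T$ are roots of unity modulo $\mathfrak p$. Hence $\mathfrak p$ contains a binomial of slope $q_0$, which is a unit in $M'$. This contradiction shows that $Z_{X,\omega}(T)\in M'$.
\end{proof}

\section{Examples}\label{sec:examples}

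\subsection{Sharpness}

\sss Let $X_1$ be the quartic K3 surface with a one-nodal reduction from \cite[\S5.3]{HN18}. Its zeta function has simple poles at $0$ and $-1/2$, and both survive the Poincar\'e specialization. The monodromy on $H^2$ is a reflection. Let $E$ be the Tate curve with parameter $t$, whose motivic integral over the extension of degree $d$ is $d(\LL-1)$. For $X=X_1\times_KE^{n-2}$ with the product volume form, we find
$$Z_{X,\omega}(T)=(\LL-1)^{n-2}\Big(T\frac{d}{dT}\Big)^{n-2}Z_{X_1,\omega_1}(T).$$
Thus $-1/2$ is a pole of order $n-1$ that is not the largest. The generalized $(-1)$-eigenspace of $\sigma$ on $H^n$ is a twist of $H^{n-2}(E^{n-2}\times_KK^a,\C)$, and it has exactly one Jordan block of size $n-1$. So both bounds in Theorem \ref{thm:main} are attained.

\subsection{Threefolds}

\sss Let $X$ be a projective Calabi-Yau threefold. If $\sigma$ has finite order on $H^3$, then all poles of $Z_{X,\omega}(T)$ are simple. If $b_3=4$ and the monodromy is maximally unipotent, then the largest pole has order four, by \cite[3.2.3 and 6.1.3]{HN18}. It accounts for the only Jordan block, so that every other pole is simple.

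\begin{remark}
Poles of order $n-2$ involve resonant strata of dimension three. The results of Section \ref{sec:strata} apply to these strata, but those of Section \ref{sec:surfaces} do not. We used in an essential way that klt surface singularities are quotient singularities, both to move cycles away from the singular points and to turn an exact volume form into a vector field. We have no substitute for these two steps in higher dimension.
\end{remark}

\end{document}
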